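\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\WW}{\mathcal W}
\newcommand{\mm}{\mathsf m}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
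\newtheorem*{mt}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Coexistence of stationary measures for the Navier--Stokes system
in the plane driven by a homogeneous Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Navier--Stokes system with Ekman damping in the whole plane,
driven by a random force whose law is invariant under all space
translations. We show that the translation invariant stationary measure need
not be unique, even if the force is centred, Gaussian, smooth,
non-degenerate, and has a finite range of dependence. For any viscosity and
damping, we construct such a force, independent over successive time
intervals, with at least any prescribed number of linearly independent
translation invariant stationary measures. The equation contains no
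deterministic force. The proof uses controllability to make the fluid follow
an error-correcting rule of Toom's type, and a version of the
Agrachev--Sarychev method in Wiener chaos to make the noise Gaussian.

\smallskip\noindent
{\bf AMS subject classifications:} 35Q30, 35R60, 60K35, 93B05.

\smallskip\noindent
{\bf Keywords:} Navier--Stokes system, homogeneous noise, phase coexistence,
controllability, Toom's theorem.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In a bounded domain, the 2D Navier--Stokes (NS) system with a sufficiently
non-degenerate noise has a unique stationary measure, whatever the viscosity
(see~\cite{HM} and the book~\cite{KS}). The statistical theory of turbulence,
however, deals with an infinite fluid stirred by a statistically
{\it homogeneous} force. We examine uniqueness in that situation, for the
system
\begin{equation}\label{NS}
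\p_tu-\nu\Delta u+au+\lag u,\nabla\rag u+\nabla p=\eta(t,x),\quad
\diver u=0,\quad x\in\R^2,
\end{equation}
with viscosity $\nu>0$ and Ekman damping $a>0$. The pressure gradient is
given by the usual singular integral (see~\eqref{Pi}), so it has no free
uniform component. The force has the form
\begin{equation}\label{noise}
\eta(t,x)=\sum_{k\ge1}\mathbb I_{[(k-1)T,kT)}(t)\,\eta_k(t-(k-1)T,x),
\end{equation}
where the $\eta_k$ are i.i.d.\ and satisfy the following condition.

\begin{description}
\item[Condition (G).] {\sl We have $\eta_1=\nabla^\perp\xi$, where $\xi$ is a
centred Gaussian field on $[0,T]\times\R^2$ with
$\E\,\xi(t,x)\xi(s,y)=Q(t,s,x-y)$, and $Q$ is a smooth function with compact
support in the last variable.}
\end{description}

Such a force is unbounded in $x$. As phase space we take the set $\HH$ of
smooth divergence-free fields $u$ such that $\curl u=O(\log^{1/2}|x|)$ and
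$u=O(\log^\gamma|x|)$ at infinity for some $\gamma$, with the topology of
$C^\infty(\R^2)$. Proposition~\ref{P:wp} shows that~\eqref{NS} is well posed
in $\HH$, so the fields $u_k=u(kT)$ form a Markov family $(u_k,\IP_u)$. A
measure on $\HH$ is called {\it homogeneous} if it is invariant under all
translations of~$\R^2$.

\begin{mt}
For any $\nu,a>0$ and any integer $q\ge1$, there are $T>0$ and a noise
$\eta^0$ satisfying~{\rm(G)} with the following property. Let $\eta'$ be any
noise satisfying~{\rm(G)} and independent of $\eta^0$. If $|\epsilon|$ is
sufficiently small and $\eta=\eta^0+\epsilon\eta'$, then the family
$(u_k,\IP_u)$ has at least $q+1$ linearly independent homogeneous stationary
measures.
\end{mt}

In particular, the noise can be non-degenerate in the strongest sense.
Indeed, let the stream function of $\eta_1'$ be the convolution of a
space-time white noise with a non-zero test function. The translates of this
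function span a dense subspace of $C^\infty(\R^3)$. Hence {\it every} smooth
divergence-free field on $[0,T]\times\R^2$ belongs to the support of the law
of~$\eta_1$.

Uniqueness and mixing for the NS system in an unbounded domain were first
obtained by Nersesyan~\cite{N}, for bounded non-degenerate noise of finite
energy. That paper covers Poincar\'e domains and, as is remarked there,
system~\eqref{NS}. It states as an open problem the uniqueness of a
translation invariant stationary measure for homogeneous noise; see also the
open problems in~\cite{KS17}. White-in-time forces were treated by Nersesyan
and Zhao~\cite{NZ} and, for initial data of infinite energy, by
Zhao~\cite{Zh}. In these works the noise decays at infinity. For the Burgers
equation on the line with homogeneous noise, uniqueness does hold once the
mean velocity is fixed~\cite{BCK,BL,DGR}. The Main Theorem answers the
question of~\cite{N} in the negative for~\eqref{NS}: Gaussianity, smoothness,
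non-degeneracy, and finite range of dependence together do not imply
uniqueness.

Non-uniqueness is known for some {\it degenerate} noises that preserve a
subspace; see~\cite{CZH} for the Lorenz system and~\cite{LLS} for the NS
system on a torus forced on one Fourier shell. The mechanism here is
different and needs infinite volume. It is the one found by Toom~\cite{T} for
cellular automata (see also~\cite{BG}): the noise creates islands of a wrong
phase, and the dynamics erodes them. The difficulty is that~\eqref{NS} has
neither a lattice nor a bistable structure to start from. Without forcing,
bounded solutions tend to zero, and the force has zero mean and no long-range
order. The proof has three parts.

\begin{itemize}
\item We show that one open-loop force, the same for all initial data in a
bounded set, can evaluate a prescribed local function of the velocity at all
points of an infinite separated set (Proposition~\ref{P:U}). This is derived
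from the far field of the pressure. We use fast flows that return to rest, as
in Coron's return method~\cite{C}, and Lie brackets, as in ensemble
control~\cite{ABS}. The idea of building logic gates from a fluid appears
in~\cite{Tao}.

\item We construct a bounded homogeneous noise which, on each time interval,
chooses new random points, evaluates a rule of Toom's type there, and stores
the results in small eddies. The storage lasts long enough for the velocity
to fall below a bound that does not depend on the evaluation stage. Hence the
rule works for {\it all} past histories, including those with large errors.

\item We reproduce the effect of this noise by a Gaussian one, up to rare
errors (Proposition~\ref{P:G}). The argument follows the extension method of
Agrachev and Sarychev~\cite{AS}, with homogeneous random fields in place of
Fourier modes. A Gaussian field is in general not a steady Euler flow, so the
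method gives only a cone of new directions. We obtain the opposite cone from
the wave equation.
\end{itemize}

We end with two remarks. First, a rescaling of $t$ and $x$ gives the theorem
with $T=1$, any $\nu>0$, and a suitable $a>0$. Second, the noise $\eta^0$ is
specially designed and is correlated in time inside each interval. We make no
claim about white-in-time noise or about the case $a=0$.

\subsection*{Notation}

$D_r(x)$ is the closed disc of radius $r$ centred at $x$, and $D_r=D_r(0)$.
We write $\varphi_x=\varphi(\cdot-x)$, $\nabla^\perp=(-\p_2,\p_1)$, and
$\lag u,v\rag=\int u\cdot v\dd x$. A set is {\it $R$-separated} if its points
are at mutual distances $\ge R$. On $\Z^2$ and $\Z^3$ we use the maximum norm.

\smallskip\noindent
$\|\cdot\|$ is the norm of $L^\infty(\R^2)$, and $\|\cdot\|_m$ is the norm of
the H\"older space $C_b^{m,1/2}(\R^2)$.

\smallskip\noindent
$X$ is the space of divergence-free fields that are bounded together with all
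their derivatives. A subset of $X$ is {\it bounded} if it is bounded in every
norm~$\|\cdot\|_m$.

\smallskip\noindent
$\DD=\{\nabla^\perp\p_1\p_2\psi:\psi\in C_0^\infty(\R^2)\}$. This space is
invariant under translations and dilations.

\smallskip\noindent
With $\Gamma=(2\pi)^{-1}\log|x|$, we set
\begin{equation}\label{Pi}
\Pi\diver S=\diver S-\nabla\p_i\p_j\Gamma*S_{ij}.
\end{equation}
The kernel is $O(|x|^{-3})$, so this makes sense for tensors $S$ with
$\int|S|(1+|x|)^{-3}\dd x<\infty$. It vanishes if $S$ is constant or is a
scalar function times the identity. Finally, $L=a-\nu\Delta$,
$B(u,v)=\frac12\Pi\diver(u\otimes v+v\otimes u)$, and $B(u)=B(u,u)$.

\section{Abstract criterion}

We say that a random set $\EE\subset\Z^3$ has {\it range} $\rho\in\mathbb N$
if the events $\{w\in\EE\}$ are independent for any family of points $w$ at
mutual distances $>\rho$. Its {\it density} is $\sup_w\IP\{w\in\EE\}$. A
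random set is {\it $\delta$-sparse} if it is almost surely contained in a
countable union of random sets $\EE_j$ whose ranges $\rho_j$ and densities
$p_j$ satisfy
$$
\sum_j\rho_j^3p_j^{1/4}\le\delta .
$$
Nothing is assumed about the joint law of the $\EE_j$. The union of a
$\delta$-sparse set and a $\delta'$-sparse set is $(\delta+\delta')$-sparse.

Let $\BB$ and $\EE$ be random subsets of $\{k\ge0\}\times\Z^2$, let $b\ge1$,
and let $e$ be a coordinate vector of $\R^2$. We assume two conditions.

\medskip
{\bf(i) Erosion.} {\sl If $w=(k,z)\in\BB\setminus\EE$, then $k\ge1$, and
there are points $w^\pm=(k-1,z^\pm)\in\BB$ with $|z^\pm-z|\le b$ and
$\pm(z^\pm-z)\cdot e\ge1$.}

\medskip
{\bf(ii) Sparseness.} {\sl The set $\EE$ is $\delta$-sparse.}

\begin{theorem}\label{T:crit}
Under Conditions {\rm(i)} and {\rm(ii)}, we have
$\IP\{w_0\in\BB\}\le C_b\,\delta$ for any $w_0$, where $C_b$ depends only
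on~$b$.
\end{theorem}

This is a variant of Toom's theorem in which the errors may have unbounded
range. Step~1 below is a form of the Toom cycles of~\cite{SST}, and Step~2 is
a counting argument of the kind used for greedy lattice animals~\cite{CGGK}.

\begin{proof}
{\it Step 1: A closed path.} Let $w_0\in\BB$, and fix $w^\pm$ for each
$w\in\BB\setminus\EE$. Call a step $w\to w^-$ a {\it descent}, a step
$w^+\to w$ an {\it ascent}, and a step $w^-\to w^+$ a {\it fork}. A
{\it valley} is a sequence of descents followed by a sequence of ascents
(either may be empty), and its {\it bottom} is the point between the two
sequences. We consider closed paths from $w_0$ made of valleys separated by
single forks.

Start from the trivial path and alternate two operations. First, at each
bottom $w\notin\EE$ insert $w\to w^-\to w^+\to w$. This splits the valley
into two, with bottoms $w^-$ and $w^+$. Second, as long as two valleys have
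the same bottom, delete the part of the path between these two visits. This
merges the two valleys. After $j$ rounds, all the bottoms outside $\EE$ are
$j$ time levels below $w_0$, so the process stops.

The final path has $n\ge1$ distinct bottoms, all in $\EE$, and $n-1$ forks.
Each descent or ascent decreases $z\cdot e$ by at least $1$, and each fork
increases it by at most $2b$. So there are at most $2b(n-1)$ descents and
ascents, and the length of the path is at most $4b^2n$.

\smallskip
{\it Step 2: Counting.} We may assume that $\delta$ is small and $p_j>0$.
Using residues modulo $\rho_j+1$, split $\EE_j$ into at most $8\rho_j^3$
parts, each having independent indicators. Give each part the weight
$\theta=p_j^{1/4}$. The sum of all the weights is at most $8\delta\le1$, so
some part contains $m\ge\theta n$ of the bottoms. Listed along the path,
these points satisfy $\sum_{i=1}^m|w_i-w_{i-1}|\le4b^2m/\theta$. The number
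of such $m$-tuples is at most
$$
e^{4b^2m}\Big(\sum_{w\in\Z^3}e^{-\theta|w|}\Big)^m\le(C\theta^{-3})^m .
$$
A tuple of distinct points lies in the given part with probability at most
$\theta^{4m}$. Summing over $m\ge1$ gives at most $2C\theta$, and summing
over the parts gives at most $16C\delta$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Preliminaries}

We write~\eqref{NS} as
\begin{equation}\label{eq}
\p_tu+Lu+B(u)=\eta,
\end{equation}
and we also consider the perturbed equation
\begin{equation}\label{eqW}
\p_tv+Lv+B(v)+2B(v,W)=g,
\end{equation}
where $W$ and $g$ are divergence-free and smooth in $x$, and $W$ is bounded
in $C_b^3$. Unless otherwise stated, solutions are smooth in $x$, and they
and their vorticities grow at most like a power of $\log|x|$, locally
uniformly in time.

Let $\beta=1/10$. For $w=(t,x)$, define
\begin{align*}
[g]_w&=\sum_r r^{-\beta}\sup_{t-r\le s\le t}
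   \int_{s-1}^s\|g(s')\|_{C^1(D_r(x))}\dd s',\\
[g]^*_w&=[g]_w+\sup_r\sup_{t-r\le s\le t}
   \int_{s-1}^sr^{-1}\|g(s')\|_{L^2(D_r(x))}\dd s',
\end{align*}
where $r=1,2,4,\dots$, and $g$ is extended by zero before the initial time.
The next three results are proved in the Appendix.

\begin{proposition}\label{P:ap}
There are $C,c>0$, depending only on $\nu$ and $a$, with the following
property. Let $v$ solve~\eqref{eqW} on $[t_*,t]$, let $w=(t,x)$ and $N\ge1$,
and assume one of the following:
\begin{itemize}
\item[\rm(a)] $W=0$, $[g]_w\le N$, and
$(|v|+|\curl v|)(t_*,y)\le N(1+|y-x|+t-t_*)^\beta$;
\item[\rm(b)] $v(t_*)=0$, $[g]_w^*\le N$, and
$\int_s^{s+1}\|W\|_{C^2}\le c/N$ for all $s$.
\end{itemize}
Then $(|v|+|\curl v|)(s,y)\le C(N^3+|y-x|+t-s)$. In case {\rm(b)}, we also
have $\|v(s)\|_{L^2(D_r(x))}\le CNr$ for $r\ge CN^3+t-s$.
\end{proposition}

\begin{proposition}\label{P:wp}
Let $t>0$, $\gamma\ge1/2$, and $\lambda(s,y)=\log(3+|y|+t-s)$. Suppose that
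$|\eta|+|\nabla\eta|\le A\lambda^{1/2}$ on $[0,t]\times\R^2$, and that
$u_0\in\HH$ satisfies $|u_0|\le A\lambda^\gamma$ and
$|\curl u_0|\le A\lambda^{1/2}$ with $s=0$. Then~\eqref{eq} has a solution on
$[0,t]$ issued from $u_0$ such that
$$
|u|\le C\lambda^{3\gamma},\qquad|\curl u|\le C\lambda^{1/2},
$$
where $C=C(A,\gamma)$ does not depend on $t$. It is the only solution with
$\curl u=O(\lambda^{1/2})$.
\end{proposition}

For $W\in X$, let $\LL_W=-2B(W,\cdot)$ be the linearised Euler operator. Let
$S_t$ be the flow of~\eqref{eq} with $\eta=0$.

\begin{lemma}\label{L:fast}
The following holds for each $m\ge1$, uniformly for $W$ and $u_0$ in bounded
subsets of~$X$.
\begin{itemize}
\item[\rm(a)] $\LL_W$ generates a group $e^{t\LL_W}$ on $X$, which is bounded
for the norm $\|\cdot\|_m$, locally uniformly in $t$.
\item[\rm(b)] Let $\alpha\in C_0^\infty(0,\tau)$, $\alpha\ge0$,
$\int\alpha=1$. The solution of~\eqref{eq} issued from $u_0$ with
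$\eta=(\p_t+L)(\alpha W)+B(\alpha W)$ satisfies
$\|u(\tau)-e^{\LL_W}u_0\|_m=O(\tau)$ as $\tau\to0$.
\item[\rm(c)] $\|S_t(u_0+KW)\|_m=O(K)$ for $0\le t\le K^{-2}$, as
$K\to\infty$.
\end{itemize}
\end{lemma}

We shall also use the following standard facts.

\smallskip
{\it Bounded solutions.} If $u_0\in L^\infty$ is divergence-free and the force
is bounded in $X$, the contraction argument of~\cite{GIM} gives a unique local
mild solution, which belongs to $X$ for $t>0$. A bound for $|u|$ on $[t-1,t]$
implies a bound for $u(t)$ in $X$. By Proposition~\ref{P:ap}(a), the solution
is global, and $|u|$ is bounded for all times in terms of $\|u_0\|$ and the
force (cf.~\cite{Z}). The flow sends bounded subsets of $X$ to bounded
subsets, and is Lipschitz on balls of the norm $\|\cdot\|_1$. If $u$ is
bounded on $(-\infty,t]$, then letting $t_*\to-\infty$ we get
\begin{equation}\label{anc}
|u(w)|\le CN^3\quad\text{whenever }[\eta]_w\le N,\ N\ge1 .
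\end{equation}
If moreover $\eta=0$, then $u=0$. Indeed, $\curl u=0$ by the maximum
principle, so $u$ is constant in $x$ and $\p_tu=-au$.

\smallskip
{\it Interior regularity.} The vorticity equation is local. Hence local
bounds for $u$, $\curl u$, and the derivatives of the force give local bounds
for all $x$-derivatives of $u$. They hold up to the initial time if $u_0$ is
smooth.

\smallskip
{\it Compactness.} Let $v_n$ solve~\eqref{eqW} with $W_n$ and $g_n$, where
$\|W_n\|_{C^2}\to0$ and $g_n\to g$ in $L^1_{\rm loc}$. Suppose that $v_n$ and
$\curl v_n$ are locally bounded and $\|v_n(t)\|_{L^2(D_r)}=O(r^{4/3})$ as
$r\to\infty$, uniformly in $n$ and locally uniformly in $t$. By the
Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly. The
growth bound controls the tail in~\eqref{Pi}, so the limit solves~\eqref{eq}
with force $g$. For uniformly bounded mild solutions, the limit is issued
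from the weak-star limit of the initial data.

\subsection{Approximate controllability of ensembles}

An {\it observable} is a function of $u$ that is a uniform limit, on each
ball of $L^\infty$, of polynomials without constant term in the functionals
$\lag u,\zeta\rag$, $\zeta\in\DD$.

\begin{proposition}\label{P:U}
Let $R,\e>0$, let $\KK\subset X$ be bounded, let $F_1,\dots,F_m$ be
observables, and let $\varphi^1,\dots,\varphi^m\in\DD$ be supported in
$D_{R/8}$. There is $R'>0$ such that, for any $n\ge1$, one can find $\tau>0$
and symmetric tensors
$\sigma^1,\dots,\sigma^n\in C_0^\infty((0,\tau)\times\R^2)$ with the
following property. Let $\Lambda$ be an $R$-separated set, partitioned into
$R'$-separated sets $\Lambda^1,\dots,\Lambda^n$. Then, for any $u_0\in\KK$,
the solution of~\eqref{eq} with force
$\Pi\diver\sum_j\sum_{x\in\Lambda^j}\sigma^j_x$ satisfies
\begin{equation}\label{U}
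\Big\|u(\tau)-u_0-\sum_{x\in\Lambda}\sum_{i=1}^m
F_i(u_0(\cdot+x))\,\varphi_x^i\Big\|\le\e .
\end{equation}
\end{proposition}

We call the sets $\Lambda^j$ the {\it colours}. It is important that $R'$
does not depend on their number.

\begin{proof}
All the choices and estimates below are uniform in $\Lambda$. For
$\varphi,\zeta\in\DD$ with $\lag\varphi,\zeta\rag=0$, set
$$
\CC u=\CC(\varphi,\zeta)u=\sum_{x\in\Lambda}\lag u,\zeta_x\rag\varphi_x .
$$
A {\it word} is a finite composition of maps $e^{\CC(\varphi,\zeta)}$ and
$S_t$.

\smallskip
{\it Step 1: Approximation by a word.} Call a polynomial $P$ in the
functionals $\lag\cdot,\zeta\rag$ {\it computable} if, for any bounded
$\KK\subset X$ and $\e>0$, there are a word $\Psi$ and $\zeta\in\DD$ such that
$$
\|\Psi u-u\|\le\e,\qquad|\lag\Psi u,\zeta_x\rag-P(u(\cdot+x))|\le\e
\qquad(u\in\KK,\ x\in\Lambda).
$$
Linear polynomials are computable. Fix two disjoint closed discs $O$ and $O'$
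in $D_{R/4}\setminus D_{R/8}$, with centres $o$ and $o'$. In the next two
paragraphs, $u$ runs over the bounded set of outputs of a word already
constructed, and $0<\lambda\ll\delta\ll1$.

{\sl One can take $\zeta$ supported in $O$.} Let
$\varphi=\delta\varphi^0((\cdot-o)/\lambda)$, where $\varphi^0$ is a unit
vector of a fixed two-dimensional subspace of $\DD$, chosen so that
$\lag\varphi,\zeta\rag=0$. Let $\zeta'=\varphi/\|\varphi\|_{L^2}^2$. As
$\zeta'$ has zero mean, $\lag u,\zeta_x'\rag=O(\lambda/\delta)$. The norm of
$\CC$ in $L^\infty$ is $O(\delta)$, so
$e^\CC u=u+\sum_x(\lag u,\zeta_x\rag+O(\delta))\varphi_x$. Thus
$\|e^\CC u-u\|=O(\delta)$ and
$\lag e^\CC u,\zeta_x'\rag=\lag u,\zeta_x\rag+O(\delta+\lambda/\delta)$.

{\sl Squares.} Let $\supp\zeta\subset O$ and $\supp\varphi\subset O'$. Then
$\CC^2=0$. Put $U=\CC u$ and $z(t)=S_t(u+KU)-KU$ for $t\le K^{-2}$. By
Lemma~\ref{L:fast}(c), $\p_tz=O(K^2)$, so $z$ is bounded in $X$. We have
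$$
\p_tz=-K^2B(U)-KLU-2KB(U,z)-Lz-B(z),
$$
whence $z(K^{-2})=u-B(U)+O(K^{-1})$. The first three terms on the right are
orthogonal to each $\zeta_x$, since $\zeta_x$ is divergence-free and vanishes
near $\supp U$. So $\CC z=U+O(K^{-2})$, and
$$
e^{-K\CC}S_{K^{-2}}e^{K\CC}u
=u-\sum_{x\in\Lambda}\lag u,\zeta_x\rag^2B(\varphi_x)+O(K^{-1}).
$$
Any smooth divergence-free field coincides on $D_1$ with an element of $\DD$.
So there is $\varphi^0\in\DD$ with $\curl B(\varphi^0)\ne0$. This function
has compact support, so there is $\zeta^0\in\DD$ with
$\lag B(\varphi^0),\zeta^0\rag=-1$. Take
$$
\varphi=(\delta\lambda)^{1/2}\varphi^0((\cdot-o')/\lambda),\qquad
\zeta'=\delta^{-1}\lambda^{-2}\zeta^0((\cdot-o')/\lambda).
$$
Then $\sum_x|B(\varphi_x)|=O(\delta)$ and
$\lag u,\zeta_x'\rag=O(\lambda/\delta)$, while
$\lag B(\varphi_y),\zeta_x'\rag$ equals $-1$ for $y=x$ and $0$ for the other
$y\in\Lambda$. Taking $K$ large, we see that the square of a computable
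polynomial is computable.

{\sl Sums.} Compute $P_1$, with some field $\zeta^1$. Then compute $P_2$ on
the resulting bounded set, with an accuracy much smaller than
$1/\|\zeta^1\|_{L^1}$. The second word hardly changes the first result, and
the first word hardly changes $P_2$, which is Lipschitz on balls of
$L^\infty$. So one word computes both polynomials, and hence their sum.

It follows that all polynomials without constant term are computable.
Approximate the $F_i$ by such polynomials, and compute them by one word, with
fields $\zeta^i$ supported in $O$. Then apply the maps
$e^{\CC(\varphi^i,\zeta^i)}=I+\CC(\varphi^i,\zeta^i)$. The resulting word
approximates the map in~\eqref{U} as closely as we wish.

\smallskip
{\it Step 2: An algebraic identity.} Let $\WW$ be the space of fields
$\nabla^\perp\psi$ with $\psi\in C_0^\infty$ and $\int\psi=0$. Define a
symmetric bilinear form $\mm=(\mm_1,\mm_2)$ by
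$$
\mm_1(w,u)=\int(w_1u_1-w_2u_2)\dd x,\qquad
\mm_2(w,u)=-\int(w_1u_2+w_2u_1)\dd x .
$$
Then $\mm_i(\nabla^\perp\psi,\nabla^\perp\chi)=\int\psi\,Q_i\chi$, where
$Q_1=\p_1^2-\p_2^2$ and $Q_2=-2\p_1\p_2$. If $\chi\in C_0^\infty$ is not
zero, the four functions $Q_i\p_k\chi$ and the constant $1$ are linearly
independent. Hence, for a given $v'\in\WW\setminus\{0\}$, the four numbers
$\mm_i(v,\p_kv')$ take arbitrary values as $v$ runs over~$\WW$.

For $w,v\in\WW$ and large $l$, put $v^l=v(\cdot-le_1)$ and
$$
A(w,v)u=\mm(v^l,u)\cdot\nabla w+\mm(w,u)\cdot\nabla v^l .
$$
The supports of $w$ and $v^l$ are disjoint, $\mm(w,\p_kw)=0$, and
$\mm(v,\p_kv')=-\mm(v',\p_kv)$. Therefore
$$
[A(w,v),A(w,v')]u=2\sum_{i,k}\mm_k(v,\p_iv')\,\mm_i(w,u)\,\p_kw .
$$
So each of the operators $N_{ik}(w)u=\mm_i(w,u)\p_kw$ is such a commutator.
Next,
$$
[N_{11}(w),N_{22}(w')]u=\mm_1(w,\p_2w')\,\mm_2(w',u)\,\p_1w
-\mm_2(w',\p_1w)\,\mm_1(w,u)\,\p_2w'.
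$$
Let $\varphi=\nabla^\perp\p_1\p_2\psi\neq0$ and
$\zeta=\nabla^\perp\p_1\p_2\psi'$ be orthogonal. With
$w=\nabla^\perp\p_2\psi$ and $w'=\frac12\nabla^\perp\Delta\psi'$, we have
$\p_1w=\varphi$ and $\mm_2(w',u)=\lag u,\zeta\rag$. So the last commutator is
$\mm_1(w,\p_2w')\lag u,\zeta\rag\varphi$. If the coefficient vanishes, write
$w'=(w'+w'')-w''$, where $\mm_2(w'',\p_1w)=0$ and $\mm_1(w,\p_2w'')=1$. In
either case, the operator $u\mapsto\lag u,\zeta\rag\varphi$ is a Lie
polynomial $\mathfrak L$ in finitely many operators $A(w,v)$. Neither
$\mathfrak L$ nor the pairs $(w,v)$ depend on~$l$.

\smallskip
{\it Step 3: The far field of the pressure.} Let $R'=l^2$, and put
$W_j=\sum_{x\in\Lambda^j}w_x$ and $V_j=\sum_{x\in\Lambda^j}v^l_x$. Let $A_j$
be the sum of the translates of $A(w,v)$ by the points of $\Lambda^j$.
Different translates act on disjoint regions, so
$\CC(\varphi,\zeta)=\sum_j\mathfrak L(A_j)$. We compare $A_j$ with
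$$
\tilde A_j=\tfrac\pi2\,l^3\,[\LL_{W_j},\LL_{V_j}].
$$
Outside $\supp v$, we have $\LL_vu=2\nabla\p_i\p_k\Gamma*(v_iu_k)$. At the
points $\pm le_1$,
$$
\p_1^3\Gamma=-\p_1\p_2^2\Gamma=\pm(\pi l^3)^{-1},\qquad
\p_1^2\p_2\Gamma=\p_2^3\Gamma=0 .
$$
Hence, for $x\in\Lambda^j$, we have, in every $C^m$ norm,
\begin{align*}
\tfrac\pi2l^3\LL_{V_j}u&=-\mm(v_x^l,u)+O(\|u\|/l)&&\text{near }\supp w_x,\\
\tfrac\pi2l^3\LL_{W_j}u&=\phantom{-}\mm(w_x,u)+O(\|u\|/l)
&&\text{near }\supp v^l_x .
\end{align*}
The other points of $\Lambda^j$ contribute $O(l^3\|u\|/R'^3)$ and are
included in the error. Since $\LL_wU=-U\cdot\nabla w$ for a constant vector
$U$, we get
$$
|\p^\alpha A_ju(y)|+l\,|\p^\alpha(\tilde A_j-A_j)u(y)|
\le C_\alpha\|u\|\,\kappa_j(y),
$$
where
$\kappa_j(y)=\sum_{x\in\Lambda^j}\big((1+|y-x|)^{-3}+(1+|y-x-le_1|)^{-3}\big)$.
As $\Lambda$ is $R$-separated, $\sum_j\kappa_j\le C(R)$. In each monomial of
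$\mathfrak L$, we use the pointwise bound for the leftmost factor and the
$L^\infty$ bound for the others. It follows that
$\tilde\CC=\sum_j\mathfrak L(\tilde A_j)$ satisfies
$\|(\tilde\CC-\CC)u\|_1\le C\|u\|/l$, with $C$ independent of $n$.

All the factors of a word are Lipschitz on balls of the norm $\|\cdot\|_1$.
So we can fix $l$, and thus $R'$, such that replacing each $e^\CC$ by
$e^{\tilde\CC}$ changes the word of Step~1 by less than $\e/3$ on~$\KK$.

\smallskip
{\it Step 4: Realisation by a force.} Now fix $n$. Write $\LL=\LL_{W_j}$ and
$\LL'=\LL_{V_j}$. On $X$ we have
$$
e^{s\LL}e^{s\LL'}-e^{s\LL'}e^{s\LL}=\int_0^s\!\!\int_0^s
e^{t\LL}e^{t'\LL'}[\LL,\LL']\,e^{(s-t')\LL'}e^{(s-t)\LL}\dd t'\dd t .
$$
By Step~3, $[\LL,\LL']$ is bounded from $L^\infty$ to $C_b^{2,1/2}$. Also,
$e^{t\LL}-I$ is $O(t)$ from $C_b^{2,1/2}$ to $C_b^{1,1/2}$ and from
$C_b^{1,1/2}$ to $L^\infty$, and the same holds for $\LL'$. So
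$$
e^{s\LL}e^{s\LL'}e^{-s\LL}e^{-s\LL'}=I+s^2[\LL,\LL']+O(s^3)
$$
in the operator norm associated with $\|\cdot\|_1$. Together with the
Lie--Trotter formulas for sums and commutators of bounded operators, this
shows that $e^{\tilde\CC}$ is a norm limit of finite products of maps
$e^{\LL_W}$, where $W=\sum_{x\in\Lambda^j}w_x$, $w\in\WW$, and the $w_x$ have
disjoint supports.

Substitute such products into the word. Then, going from the first factor to
the last, replace each $e^{\LL_W}$ by the flow of Lemma~\ref{L:fast}(b), with
$\tau$ small for the bounded set reached at that moment. This
gives~\eqref{U}. Finally, any $w\in\WW$ is the divergence of a symmetric
tensor of class $C_0^\infty$. Indeed, its stream function is
$\p_1\psi_1+\p_2\psi_2$ with $\psi_i\in C_0^\infty$, and one can take
$S_{11}=-2\p_2\psi_1$, $S_{22}=2\p_1\psi_2$, and
$S_{12}=\p_1\psi_1-\p_2\psi_2$. So the force has the required form.
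\end{proof}

\subsection{Memory cells}

In this subsection, $I$ denotes any interval $[s_1,s_2]\subset[0,q]$ with
integer ends, possibly equal. Fix a continuous non-decreasing function
$\vartheta:\R\to[0,q]$ that equals $s$ on $[s-\frac13,s+\frac13]$ for
$s=0,\dots,q$.

\begin{proposition}\label{P:mem}
There are $\Phi\in\DD\setminus\{0\}$, numbers $\tau_0,\e>0$ with
\begin{equation}\label{eps}
\e\|\Phi\|_{L^1}\le\tfrac18\|\Phi\|_{L^2}^2,
\end{equation}
and a smooth $\tau_0$-periodic symmetric tensor $h(t,x)$, vanishing for $t$
near $0$, with the following property. For any $M>0$, there is $R_0$ such
that $\Phi$ and $h$ are supported in $\{|x|<R_0\}$ and the assertions below
hold. Let $\Lambda$ be $3R_0$-separated, and let $u$ be a solution on
$[0,J\tau_0]$, $J\in\mathbb N$, with $|u|\le M$ and with force
$h_\Lambda=\Pi\diver\sum_{x\in\Lambda}h_x$.
\begin{itemize}
\item[\rm(a)] If $x\in\Lambda$ and $|u(0)-c\,\Phi_x|\le\e$ on $D_{2R_0}(x)$
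for some $c\in I$, then $|u(J\tau_0)-c'\Phi_x|\le\e$ on $D_{R_0}(x)$ for some
$c'\in I$.
\item[\rm(b)] If $J\ge R_0$ and $\dist(y,\Lambda)\ge R_0$, then
$|u(J\tau_0,y)|\le\e/2$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: One cell and one period.} Take $\Phi^0\in\DD\setminus\{0\}$, and
put
$$
H=e^{-\tau_1L},\qquad
\ell(u)=\lag u,\Phi^0\rag/\lag H\Phi^0,\Phi^0\rag,\qquad
Pu=\ell(u)H\Phi^0 .
$$
The Fourier transform of $\Phi^0$ does not vanish identically near the
origin. So the norm of $P$ in $L^\infty$ grows subexponentially in $\tau_1$,
and we can fix $\tau_1$ with $e^{-a\tau_1}(1+\|P\|)\le1/4$. Let
$\e^0=\lag H\Phi^0,\Phi^0\rag/(8\|\Phi^0\|_{L^1})$. Truncating the heat
kernel, we find $\varphi^0\in\DD$ with $(q+1)\|\varphi^0-H\Phi^0\|\le\e^0/8$.
Set $(\Phi,\varphi,\e)=\lambda(\Phi^0,\varphi^0,\e^0)$ with a small
$\lambda>0$. Then~\eqref{eps} holds.

Let $\|u_0-c\,\Phi\|\le\e$ with $c\in I$, and put $u'=S_{\tau_1}u_0$ and
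$\hat c=\ell(u')/\lambda$. The nonlinear term contributes $O(\lambda^2)$, so
$\|u'-cH\Phi\|\le2e^{-a\tau_1}\e$. Hence $|\hat c-c|\le1/8$, so that
$\vartheta(\hat c)\in I$, and
$$
\|u'-\hat cH\Phi\|=\|(\mathrm{Id}-P)(u'-cH\Phi)\|\le\e/2 .
$$
The fields $u'$ form a bounded subset of $X$. By Proposition~\ref{P:U} with
$\Lambda=\{0\}$, some force realises the map
$u'\mapsto u'-\hat c\varphi+\vartheta(\hat c)\Phi$ with accuracy $\e/8$. One
period of $h$ consists of a pause of length $\tau_1$ followed by this force.
Thus
\begin{equation}\label{period}
\|u(0)-c\,\Phi\|\le\e,\ c\in I\quad\Longrightarrow\quad
\|u(\tau_0)-c'\Phi\|\le\tfrac34\e\ \text{ for some }c'\in I .
\end{equation}
For small $\lambda$, we also have
\begin{equation}\label{small}
\|S_tu_0\|\le\e/2\quad\text{if }\|u_0\|\le\e\text{ and }t\ge\tau_1 .
\end{equation}

{\it Step 2: Many cells.} Suppose that (b) fails along a sequence
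$R_0\to\infty$. Move $(J\tau_0,y)$ to the origin and pass to the limit. We
get a non-zero bounded solution on $(-\infty,0]$ with zero force, which is
impossible.

Suppose that (a) fails along a sequence $R_0\to\infty$. We may assume that
$x=0$, that $I$ is fixed, and that $J\ge1$ is the first index of failure. On
the last period, a subsequence converges to a solution with force $h_{\{0\}}$
to which~\eqref{period} applies. With the resulting number $c'$, there are
points $y\in D_{R_0}$ where $|u(J\tau_0)-c'\Phi|>\e$, and they must tend to
infinity. So $|u(J\tau_0,y)|>\e$ eventually. Move $y$ to the origin; the
force then tends to zero. If $J\to\infty$ along a subsequence, we conclude as
for (b). If $J$ stays bounded, the limit has initial norm at most $\e$, and
this contradicts~\eqref{small}.
\end{proof}

\subsection{A bounded noise that corrects errors}\label{S:ideal}

Fix $\delta_0>0$ so small that $C_{13}\,\delta_0\le1/16$, where $C_{13}$ is
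the constant of Theorem~\ref{T:crit} for $b=13$. The order of the following
choices matters.

\smallskip
{\it 1. A priori bounds.} The forces $h_\Lambda$ for which the $h_x$ have
disjoint supports are bounded in $X$. Let $N_0=1+\sup[h_\Lambda]_w$, and let
$M_0=CN_0^3$ be the bound in~\eqref{anc}. Let $\KK\subset X$ be a bounded set
that contains $u(t)$ whenever $u$ is driven by such a force and $|u|\le M_0$
on $[t-1,t]$. Let $M\ge M_0$ be a bound, for all times, for the solutions with
such a force and with initial norm at most $M_0+q\|\Phi\|+\e$. Take $R_0$ from
Proposition~\ref{P:mem} for this~$M$.

\smallskip
{\it 2. Random points.} Let $R\ge10R_0$ and $d=KR$ with $K\ge1$. For
$z\in\Z^2$, let $Q_z=dz+[-\frac d2,\frac d2]^2$ and $Q_z'=dz+(-d,d)^2$. Put
$e=e_1$ and $e'=(e_1+e_2)/\sqrt2$. Let $G$ and $G'$ be independent copies of
$\p_e\p_{e'}(\theta(\cdot/R)*\Xi)$, where $\Xi$ is a white noise on $\R^2$ and
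$\theta\ne0$ is a fixed test function supported in $D_{1/3}$. Define
$$
\hat\Lambda=\{x:G(x)>G(y)\text{ whenever }0<|y-x|\le R\}.
$$
This set is $R$-separated. The law of $\hat\Lambda/R$ does not depend on $R$,
is homogeneous, and has a finite range of dependence. It is not concentrated
on the empty set, because $G$ has full support in $C^2$ of any disc.

Take independent copies $\hat\Lambda_k$, and consider the following two sets
of points $(k,z)$: those for which $\hat\Lambda_k\cap Q_z=\emptyset$, and
those for which $\dist(\hat\Lambda_k\cap Q_z',\hat\Lambda_{k-1})<3R_0$. Their
ranges are bounded by an absolute constant. The density of the first tends to
zero as $K\to\infty$, and that of the second is $O(K^2R_0^2/R^2)$. We fix
$K$, and then $R$, such that both sets are $\delta_0/3$-sparse.

\smallskip
{\it 3. The rule.} For a square $Q$, let
$b_Q(u)=\sup_{y\in Q}|\lag u,\Phi_y\rag|/\|\Phi\|_{L^2}^2$, and write
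$b_z=b_{Q_z}$. Set
$$
F(u)=\max_{j=\pm1}\,\min_{i=\pm1}\vartheta\big(b_{Q^{ij}}(u)\big),\qquad
Q^{ij}=10d\,(i,j)+[-2d,2d]^2 .
$$
Replacing the squares by finite nets and using the Weierstrass theorem, we
see that $F$ is an observable. Let $R'$ be given by Proposition~\ref{P:U} for
$R$, $\KK$, $F$, $\Phi$, and the accuracy~$\e/2$.

\smallskip
{\it 4. Colours.} Given $G$, the values $G'(x)$, $x\in\hat\Lambda$, are
i.i.d. We use them to give each point one of $n$ equiprobable colours. Delete
every point that has another point of its colour at distance less than $R'$,
and call the remaining coloured set $\Lambda$. The set of $(k,z)$ for which a
point of $\hat\Lambda_k\cap Q_z$ is deleted has density $O(1/n)$, and its
range does not depend on $n$. Fix $n$ such that it is $\delta_0/3$-sparse.
Proposition~\ref{P:U} now gives a time $\tau$ and a force on $[0,\tau]$,
which we call the {\it evaluation force}.

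We say that $z$ is {\it regular} for a pair $(\Lambda',\Lambda)$ if
$$
\Lambda\cap Q_z\ne\emptyset\quad\text{and}\quad
\dist(\Lambda\cap Q_z',\Lambda')\ge3R_0 .
$$
By construction,
\begin{equation}\label{irr}
\{(k,z):z\text{ is not regular for }(\Lambda_{k-1},\Lambda_k)\}
\quad\text{is $\delta_0$-sparse.}
\end{equation}

{\it 5. The storage time.} Fix a smooth function $\gamma$ on $[0,\tau]$ that
equals $0$ near $0$ and $1$ near $\tau$. For $s=0,\dots,q$, the
{\it starting force} is the force for which
$s\gamma(t)\sum_{x\in\Lambda}\Phi_x$ solves~\eqref{eq}. Let $A$ be a common
bound in $C_b^1$ for the evaluation forces, the starting forces, and the
forces $h_\Lambda$. Choose an integer $J\ge\max(R_0,1/\tau_0)$ so large that
the following holds. If a force $f$ is bounded by $A$ in $C_b^1$ and equals
$h_\Lambda$ on a time interval of length $2J\tau_0$, then $[f]_w\le N_0$ on
the second half of this interval. This is possible because
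$\sum r^{-\beta}<\infty$.

Let $T=\tau+2J\tau_0$. Define $f_\Lambda$ on $[0,T]$ to be the evaluation
force followed by $2J$ periods of~$h_\Lambda$.

\begin{proposition}\label{P:rule}
Let $\Lambda$ and $\Lambda'$ be $R$-separated sets with $n$ colours, each
colour being $R'$-separated. Let $u$ be a bounded solution on $(-\infty,T]$
whose force is bounded in $X$, is bounded by $A$ in $C_b^1$, equals
$h_{\Lambda'}$ on $[-2J\tau_0,0]$, and equals $f_\Lambda$ on $[0,T]$. Let $z$
be regular for $(\Lambda',\Lambda)$, and let $s\in\{0,\dots,q\}$.
\begin{itemize}
\item[\rm(a)] If there is $j=\pm1$ such that
$b_{z+10(i,j)}(u(0))\ge s-\frac13$ for both $i=\pm1$, then
$b_z(u(T))\ge s-\frac18$.
\item[\rm(b)] If for each $j=\pm1$ there is $i=\pm1$ such that
$b_{z'}(u(0))\le s+\frac13$ whenever $|z'-z-10(i,j)|\le3$, then
$b_z(u(T))\le s+\frac18$.
\end{itemize}
\end{proposition}

\begin{proof}
By~\eqref{anc} and the choice of $J$, we have $|u|\le M_0$ on $[-J\tau_0,0]$.
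So $u(0)\in\KK$, and $u(\tau)$ is within $\e/2$ of
$u(0)+\sum_{x\in\Lambda}c_x\Phi_x$, where $c_x=F(u(0,\cdot+x))\in[0,q]$. In
particular, $|u|\le M$ on $[\tau,T]$.

Let $x\in\Lambda\cap Q_z'$. By regularity and Proposition~\ref{P:mem}(b),
$|u(0)|\le\e/2$ on $D_{2R_0}(x)$. Hence $|u(\tau)-c_x\Phi_x|\le\e$ on this
disc, and Proposition~\ref{P:mem}(a) applies. Also, the square $x+Q^{ij}$
contains $Q_{z+10(i,j)}$ and is covered by the squares $Q_{z'}$ with
$|z'-z-10(i,j)|\le3$.

In case (a), it follows that $c_x\in[s,q]$. So $u(T)$ is within $\e$ of
$c'\Phi_x$ on $D_{R_0}(x)$ for some $c'\ge s$. We take $x\in\Lambda\cap Q_z$
and use~\eqref{eps}.

In case (b), we have $c_x\in[0,s]$ for all $x\in\Lambda\cap Q_z'$. Let
$y\in Q_z$. At most one disc $D_{R_0}(x)$, $x\in\Lambda$, meets
$\supp\Phi_y$, and its centre lies in $Q_z'$. By both parts of
Proposition~\ref{P:mem}, on $\supp\Phi_y$ the field $u(T)$ is within $\e$ of
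$0$ or of $c'\Phi_x$ with $c'\in[0,s]$. The Cauchy--Schwarz inequality
and~\eqref{eps} finish the proof.
\end{proof}

\subsection{Gaussian approximation}

We work with a countable family of independent white noises on $\R^2$, which
includes those defining $G$ and $G'$. A {\it Gaussian field} is a finite sum
of convolutions of these noises with test functions. A {\it polynomial field}
is a polynomial in finitely many Gaussian fields. Both classes are stable
under translation and differentiation. A random field has {\it range} $\rho$
if its restrictions to sets at mutual distances $>\rho$ are independent.

Random fields on $[0,T]\times\R^2$ are extended to $t\ge0$ as
in~\eqref{noise}, with a new copy of the probability space on each interval,
and by zero to $t<0$. A divergence-free field $\RR$ is
{\it $\delta$-negligible} if
$$
\{(k,z):[\RR]^*_{(kT,dz)}>\delta\}\quad\text{is $\delta$-sparse.}
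$$
The sum of a $\delta$-negligible field and a $\delta'$-negligible field is
$(\delta+\delta')$-negligible. If $\int_0^T\|\RR\|_{C^1}\dd t\le\delta$
almost surely, then $\RR$ is $C\delta$-negligible. Let $p=400$ and
$$
\tn g=\sup_t\big(\E\|g(t)\|_{C^3(D_3)}^p\big)^{1/p}.
$$

\begin{lemma}\label{L:neg}
For any $\delta>0$, there is $c>0$ with the following property. If the pair
$(g,\sigma)$ is homogeneous and has range $\rho\ge1$, if $\diver g=0$, and if
$\rho^{13}(\tn g+\tn\sigma)^p\le c$, then $\RR=g+\Pi\diver\sigma$ is
$\delta$-negligible.
\end{lemma}

\begin{proof}
Let $\varkappa=\tn g+\tn\sigma$. For $y\in\Z^2$, let $Y(t,y)$ be the sum of
the norms of $g(t)$ and $\sigma(t)$ in $C^3(D_3(y))$. Then
$\|\RR(t)\|_{C^1(D_1(y))}\le C\sum_{y'}(1+|y-y'|)^{-3}Y(t,y')$. Splitting the
sum into dyadic annuli, we obtain, for $w=(t,x)$,
$$
[\RR]_w^*\le C\sup_r\big(r^{-\beta/2}Y_r+\bar Y_r\big).
$$
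Here $Y_r$ is the largest time integral of $\max_{y\in D_r(x)}Y(\cdot,y)$
over one of the $O(r)$ intervals $[(k-1)T,kT]$ that meet $[t-r-1,t]$. The
quantity $\bar Y_r$ is defined likewise, with the quadratic mean over $y$ in
place of the maximum.

We have $\E Y_r^p\le Cr^3\varkappa^p$. By the Marcinkiewicz--Zygmund
inequality, the average of $Y^2$ over $D_r(x)$ differs from its expectation by
$O(\varkappa^2\min(1,\rho/r))$ in $L^{p/2}$. So, for small $\varkappa$, the
set of $(k,z)$ for which $C(r^{-\beta/2}Y_r+\bar Y_r)>\delta$ has density
$$
p_r\le C_\delta\,\varkappa^p\big(r^{-17}+r\min(1,\rho/r)^{200}\big).
$$
Its range is $O(r+\rho)$, and
$\sum_r(r+\rho)^3p_r^{1/4}\le C_\delta(\rho^{13}\varkappa^p)^{1/4}$.
\end{proof}

A {\it $\delta$-corrector} is a smooth divergence-free random field $W$ that
vanishes for $t$ near $0$ and $T$, is bounded in $C_b^3$ by a deterministic
constant, and satisfies $\int_0^T\|W\|_{C^3}\dd t\le\delta$ almost surely. A
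random force $f$ is {\it attainable} if, for any $\delta>0$, there are
finitely many $\chi_j\in C_0^\infty(0,T)$, Gaussian fields $g_j$, a
$\delta$-corrector $W$, and a $\delta$-negligible field $\RR$ such that
\begin{equation}\label{att}
\sum_j\chi_j(t)\nabla^\perp g_j(x)=f+\p_tW+B(W)+\RR .
\end{equation}
The left-hand side satisfies Condition~(G). The aim of this subsection is the
following result.

\begin{proposition}\label{P:G}
The random force $f_\Lambda$ of Section~\ref{S:ideal} is attainable.
\end{proposition}

Correctors can be added. Indeed,
$\|B(W,W')\|_{C^1}\le C\|W\|_{C^3}\|W'\|_{C^3}$, so the cross term is as
negligible as we wish if $W'$ is chosen after $W$. This has two consequences.
\begin{itemize}
\item A sum of attainable forces is attainable.
\item If, for any $\delta$, there are a $\delta$-corrector $W$ and a
$\delta$-negligible $\RR$ such that $f+\p_tW+B(W)+\RR$ is attainable, then
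$f$ is attainable.
\end{itemize}
Call a time-independent field $U$ {\it available} if $\chi(t)U$ is attainable
for any $\chi\in C_0^\infty(0,T)$. Available fields form a vector space, which
contains $\nabla^\perp g$ for every Gaussian field $g$. By Lemma~\ref{L:neg},
if the fields $\Pi\diver\sigma_n$ are available, and the $\sigma_n-\sigma$ are
homogeneous, have a common range, and tend to zero in the norm $\tn\cdot$,
then $\Pi\diver\sigma$ is available. The same holds for attainable forces. We
call this a {\it limit at fixed range}.

\begin{lemma}\label{L:minus}
Let $\psi$ be a polynomial field such that $U=\nabla^\perp\psi$ is available.
Then $-\chi^2B(U)$ is attainable for any $\chi\in C_0^\infty(0,T)$.
\end{lemma}

\begin{proof}
Let $K$ be large. Let $\theta$ be the convolution of the indicator of
$\{y:\|\psi\|_{C^7(D_2(y))}\le K\}$ with a mollifier supported in $D_1$, and
put $\tilde U=\nabla^\perp(\theta\psi)$. Then $\|\tilde U\|_{C^6}\le CK$. As
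$\psi$ has moments of all orders, $\tn{\tilde U-U}$ and
$\tn{\tilde U\otimes\tilde U-U\otimes U}$ decay faster than any power of $K$.
The range of these fields does not depend on~$K$.

Choose a smooth $1$-periodic function $\varpi$ with $\int_0^1\varpi^2=1$,
$\int_0^1|\varpi|\le K^{-2}$, and $\|\varpi\|_{C^1}\le CK^6$. Let
$P(t)=\int_0^t(1-\varpi^2)$, so that $|P|\le1$. Set
$$
\alpha(t)=\chi(t)\varpi(K^4t),\qquad
W=\alpha\tilde U+K^{-4}\chi^2P(K^4t)B(\tilde U).
$$
Then $W$ is an $O(1/K)$-corrector, and
$$
\p_tW+B(W)=\alpha'\tilde U+\chi^2B(\tilde U)+\RR,\qquad
\int_0^T\|\RR\|_{C^1}\dd t\le C/K .
$$
Since $\alpha'$ grows polynomially in $K$, Lemma~\ref{L:neg} shows that, for
any $\delta$ and large $K$, the force $-\chi^2B(U)+\p_tW+B(W)$ differs from
the attainable force $\alpha'U$ by a $\delta$-negligible field.
\end{proof}

\begin{lemma}\label{L:plus}
Let $U$ be as in Lemma~\ref{L:minus}, and let $V=\nabla^\perp g$, where $g$ is
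a Gaussian field. Then $B(U,V)$ is available.
\end{lemma}

\begin{proof}
It suffices to show that $+\chi^2B(V)$ is attainable. Indeed, then so is
$$
-\chi^2B(\lambda U\pm V/\lambda)+\chi^2B(V/\lambda)
=\mp2\chi^2B(U,V)-\lambda^2\chi^2B(U).
$$
We let $\lambda\to0$ at fixed range, and note that any element of
$C_0^\infty(0,T)$ is a difference of squares of two such elements.

Let $V_s=\cos(s\sqrt{-\Delta})V$. By the finite speed of propagation of
waves, the stream function of $V_s$ is a Gaussian field of range $O(1+|s|)$.
Take $\kappa\in C_0^\infty(\R)$ with $\kappa\ge0$ and $\kappa(0)=1$, and put,
for large $\rho$,
$$
\Sigma=\sum_{s\in\rho^{-1/4}\Z}\kappa(s/\rho)B(V_s).
$$
By Lemma~\ref{L:minus}, applied to the terms with $s\neq0$, the force
$\chi^2(B(V)-\Sigma)$ is attainable. It remains to show that $\chi^2\Sigma$ is
$\delta$-negligible for large~$\rho$.

The field $\Sigma$ belongs to the second Wiener chaos. The modulus of
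$B(\nabla^\perp e^{ik\cdot x},\nabla^\perp e^{il\cdot x})$ is at most
$$
|k^\perp\cdot l|\,\big||k|^2-|l|^2\big|\,/\,|k+l|\le|k|\,\big||k|^2-|l|^2\big| .
$$
Let $\phi$ be the spectral density of $g$, which is a Schwartz function, and
let $H(k,l)=\sum_s\kappa(s/\rho)\cos(s|k|)\cos(s|l|)$. Then
$$
\E|\p^\alpha\Sigma(0)|^2\le C\iint(1+|k|+|l|)^{2|\alpha|+4}
(|k|-|l|)^2H(k,l)^2\phi(k)\phi(l)\dd k\dd l .
$$
We always have $|H|\le C\rho^{5/4}$, so the region $|k|+|l|>\rho^{1/4}$
contributes less than any power of $1/\rho$. In the remaining region, the
Poisson summation formula gives
$|H|\le C\rho^{5/4}(1+\rho\,||k|-|l||)^{-2}$. The integral is therefore
$O(\rho^{-1/2})$. By the equivalence of moments in a Wiener chaos and the
Sobolev embedding, $\tn\Sigma=O(\rho^{-1/4})$.

The field $\Sigma$ need not have a finite range, so we split it. We have
$\Sigma=\Pi\diver S$, where $S$ is the centred version of
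$\sum_s\kappa(s/\rho)V_s\otimes V_s$. Its range is $O(\rho)$, and
$\tn S=O(\rho^{5/4})$. Let $\theta$ be a radial mollifier at scale $\rho^3$.
Then
$$
\Sigma=(\Sigma-\theta*\Sigma)+\Pi\diver(\theta*S).
$$
The first term equals $\nabla^\perp(\Gamma-\theta*\Gamma)*\curl\diver S$. By
the mean value property, $\Gamma-\theta*\Gamma$ is supported in a disc of
radius $O(\rho^3)$. So this term has range $O(\rho^3)$, and its norm is at
most $2\tn\Sigma$. The field $\theta*S$ also has range $O(\rho^3)$, and
$\tn{\theta*S}=O(\rho^{5/4}\rho^{-2})$ by the Marcinkiewicz--Zygmund
inequality. Since $\rho^{39}\rho^{-p/4}\to0$, Lemma~\ref{L:neg} applies.
\end{proof}

\begin{lemma}\label{L:poly}
For any unit vector $e$ and any Gaussian fields $g_1,\dots,g_m$, the field
$\Pi\diver(\p_eg_1\cdots\p_eg_m\;e\otimes e)$ is available.
\end{lemma}

\begin{proof}
By rotation, assume that $e=e_1$. Let $\mathcal A$ be the set of polynomial
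fields $\psi$ such that all the fields $\nabla^\perp\p^\alpha\psi$ are
available. It contains the Gaussian fields. Put
$$
\JJ_g\psi=\nabla^\perp g\cdot\nabla\Delta\psi+\nabla^\perp\psi\cdot\nabla\Delta g,
$$
so that $\nabla^\perp\JJ_g\psi=2\Delta B(\nabla^\perp\psi,\nabla^\perp g)$. By
Lemma~\ref{L:plus} and the Leibniz rule, $\JJ_g$ maps $\mathcal A$ into itself
for every Gaussian field~$g$.

Take two white noises $\Xi',\Xi''$ independent of the $g_j$, and a real test
function $\theta$ with $\|\theta\|_{L^2}=1$. For $N\ge1$, put
$Z=(\theta e^{iNx_2})*(\Xi'+i\Xi'')$. Its real and imaginary parts are
Gaussian fields. We have $Z=ze^{iNx_2}$, where the law of $z$ does not depend
on $N$, $\E|z|^2=2$, and $\E z(x)z(y)=0$. Note that
$$
\JJ_g(ce^{iNx_2})=\big(-iN^3c\,\p_1g+O(N^2)\big)e^{iNx_2},
$$
where the remainder is a polynomial in $N$ whose coefficients are linear
differential expressions in $c$. With $P=\p_1g_1\cdots\p_1g_m$, it follows
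that
$$
\psi:=N^{-3m}\JJ_{g_m}\cdots\JJ_{g_1}\re(i^mZ)
=\re\big((Pz+O(N^{-1}))e^{iNx_2}\big)
$$
belongs to $\mathcal A$. Let $S_N$ be the symmetric part of
$N^{-2}\nabla^\perp\psi\otimes\nabla^\perp\re Z$. By Lemma~\ref{L:plus},
$\Pi\diver S_N$ is available. Average it over independent copies of
$(\Xi',\Xi'')$. By the law of large numbers, a limit at fixed range shows that
$\Pi\diver\bar S_N$ is available, where $\bar S_N$ is the expectation of $S_N$
with respect to $(\Xi',\Xi'')$. The terms containing $e^{\pm2iNx_2}$ have zero
expectation. So $\bar S_N$ is a polynomial in $1/N$, whose coefficients are
polynomial fields and whose constant term is $P\,e_1\otimes e_1$. We let
$N\to\infty$, again at fixed range.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:G}]
Up to a multiple of the identity, any symmetric matrix is a linear
combination of $e\otimes e$ and $e'\otimes e'$, where $e$ and $e'$ are the
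vectors of Section~\ref{S:ideal}. So
$$
f_\Lambda=\Pi\diver(\sigma\,e\otimes e+\sigma'e'\otimes e'),
$$
where the scalar fields $\sigma$ and $\sigma'$ are smooth, have deterministic
bounds on all their derivatives, and vanish for $t$ near $0$ and $T$. For
some $\rho$, their values at $(t,x)$ are measurable functions, independent of
$x$, of the restriction of $(G,G')(\cdot+x)$ to $D_\rho$. We treat $\sigma$;
the argument for $\sigma'$ is the same. Using a fine partition of unity in
time and a limit at fixed range, we only need to show that
$\Pi\diver(\sigma(t)\,e\otimes e)$ is available for each fixed~$t$.

By the martingale convergence theorem and the density of polynomials in
Gaussian $L^p$ spaces, $\sigma(t,0)$ is an $L^p$ limit of polynomials in
finitely many values $G(y)$, $G'(y)$ with $y\in D_\rho$. Let $P_n$ be the
corresponding polynomial fields. The translates of $G$ and $G'$ have the form
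$\p_eg$, so $\Pi\diver(P_n\,e\otimes e)$ is available by Lemma~\ref{L:poly}.
For a mollifier $\theta$, the field $\theta*P_n$ is a limit of finite linear
combinations of translates of $P_n$. Further, $\theta*P_n\to\theta*\sigma(t)$
as $n\to\infty$, and $\theta*\sigma(t)\to\sigma(t)$ as $\theta$ concentrates
at the origin. All three are limits at fixed range.
\end{proof}

\subsection{Completion of the proof}

Let $\delta\le\delta_0$ be small; it is fixed in Step~2. By
Proposition~\ref{P:G}, with a sufficiently small parameter in~\eqref{att},
there are a noise $\eta^0$ satisfying~(G) and a $\delta$-corrector $W$ such
that $\eta^0-f_\Lambda-\p_tW-LW-B(W)$ is $\delta/2$-negligible. Here we used
$\|LW\|_{C^1}\le C\|W\|_{C^3}$. By Lemma~\ref{L:neg}, $\epsilon\eta'$ is
$\delta/2$-negligible for small $|\epsilon|$. So
$\eta=\eta^0+\epsilon\eta'$ satisfies
$$
\eta=f+\p_tW+LW+B(W)+\RR,\qquad t\ge0,
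$$
where $\RR$ is $\delta$-negligible and $f$ equals $f_{\Lambda_k}$ on the
$k$th interval.

\smallskip
{\it Step 1: Initial data.} Fix $s\in\{0,\dots,q\}$. Let $\Lambda_0$ be a copy
of $\Lambda$ independent of the noise, and let $\Lambda_{-1}=\emptyset$. On
$[-T,0]$, define $f$ to be the starting force for $s$ and $\Lambda_0$,
followed by $2J$ periods of $h_{\Lambda_0}$. Put $f=0$ for $t<-T$. Let $u$ be
the solution that vanishes for $t\le-T$ and is driven by $f$ for $t<0$ and by
$\eta$ for $t\ge0$. Then $u_0=u(0)$ lies in a bounded subset of $X$, has a
homogeneous law, and is independent of $\eta$. As at the end of the proof of
Proposition~\ref{P:rule}, we have
\begin{equation}\label{init}
|b_z(u_0)-s|\le\tfrac18\quad\text{if }\Lambda_0\cap Q_z\ne\emptyset .
\end{equation}
The field $v=u-W$ solves~\eqref{eqW} with $g=f+\RR$, and $v(kT)=u_k$.

\smallskip
{\it Step 2: Stability of the rule.} Let $\EE$ be the set of $(k,z)$,
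$k\ge0$, such that $z$ is not regular for $(\Lambda_{k-1},\Lambda_k)$ or
$[\RR]^*_{(kT,dz)}>\delta$. By~\eqref{irr}, it is $2\delta_0$-sparse. We claim
that, if $\delta$ is small enough, then for $(k,z)\notin\EE$ with $k\ge1$ the
implications (a) and (b) of Proposition~\ref{P:rule} hold for the pair
$(u_{k-1},u_k)$, with $\frac13$ in place of $\frac18$.

This is a deterministic statement. Suppose that it fails for a sequence of
realisations with $\delta\to0$, and move $(kT,dz)$ to $(T,0)$. Let
$N=1+\sup[f]_w^*$, the supremum being taken over all $w$ and all possible
$f$. By Proposition~\ref{P:ap}(b) at the point $(T,0)$, the compactness
property applies to the fields $v$. Along a subsequence, the fields $v$, the
forces $f$, and the coloured sets $\Lambda_{k-1}$ and $\Lambda_k$ converge
locally. For any fixed $w=(t,x)$ with $t\le T$, we have
$[\RR]_w^*\le C(w)\delta\to0$. So Proposition~\ref{P:ap}(b) at $w$ bounds the
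limit by $CN^3$ at this point.

The limit is thus a bounded solution on $(-\infty,T]$ of the kind considered
in Proposition~\ref{P:rule}. The regularity of $z$ passes to the limit, since
$Q_z$ is closed and $Q_z'$ is open, and so do the hypotheses of (a) and (b).
This contradicts Proposition~\ref{P:rule} and proves the claim.

\smallskip
{\it Step 3: Application of the criterion.} Consider the sets
$$
\BB^-=\{(k,z):b_z(u_k)<s-\tfrac13\},\qquad
\BB^+=\{(k,z):b_z(u_k)>s+\tfrac13\}.
$$
By~\eqref{init} and Step~2, both satisfy Condition~(i) with $b=13$: the first
with the vector $e_2$, and the second with the vector $e_1$.
Theorem~\ref{T:crit} gives
\begin{equation}\label{phase}
\IP\{u_k\in\mathcal O_s\}\ge\tfrac34\quad\text{for all }k\ge0,\qquad
\mathcal O_s=\{u:|b_0(u)-s|\le\tfrac13\}.
\end{equation}

{\it Step 4: Stationary measures.} By the Gaussian tail bound, $\eta$
satisfies the hypothesis of Proposition~\ref{P:wp} for $t=kT$ with a random
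constant whose law is tight in $k$. Hence, with probability close to $1$
uniformly in $k$, the field $u_k$ belongs to the closed set
$$
\HH_C=\{u\in\HH:|u|\le C\log^{3/2}(3+|x|),\ |\curl u|\le C\log^{1/2}(3+|x|)\}
$$
when $C$ is large. By interior regularity, the laws of the $u_k$ are tight in
$C^\infty(\R^2)$. For a fixed force, the time-$T$ map is continuous on each
$\HH_C$, by compactness and uniqueness. So the Bogolyubov--Krylov argument
applies: any limit point $\mu_s$ of the Ces\`aro means of these laws is
concentrated on $\HH$ and is stationary. It is homogeneous, since the law of
each $u_k$ is.

The sets $\mathcal O_s$ are closed and disjoint, and
$\mu_s(\mathcal O_s)\ge3/4$ by~\eqref{phase}. Thus the matrix
$(\mu_s(\mathcal O_{s'}))$ is strictly diagonally dominant, and
$\mu_0,\dots,\mu_q$ are linearly independent. The Main Theorem is proved.\qed

\section{Appendix}

Below, $\chi$ is a cut-off function equal to $1$ on $D_1$ and supported in
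$D_2$, and $\chi_\rho=\chi(\cdot/\rho)$. If
$\nabla p=-\nabla\p_i\p_j\Gamma*S_{ij}$, then splitting $S$ at $|y|=4\rho$
shows that, for a suitable constant $\bar p$,
\begin{equation}\label{press}
\|p-\bar p\|_{L^2(D_{2\rho})}\le C\|S\|_{L^2(D_{4\rho})}
+C\rho^2\int_{|y|>4\rho}|S|\,|y|^{-3}\dd y .
\end{equation}

\subsection{Proof of Proposition~\ref{P:ap}}

We adapt the method of Zelik~\cite{Z} (see also~\cite{G}), which combines
local energy estimates with the maximum principle for $\omega=\curl v$.

Let $w=(0,0)$ and $\varpi=\sup_s\int_s^{s+1}\|W\|_{C^2}$. We choose a small
$\kappa$, then a large $C_1$ and a small $c$, and set
$$
\rho_0=C_1N^3,\qquad m(s,y)=(\rho_0^2+s^2+|y|^2)^{1/2}.
$$
In case (a), let $\mu(\rho)=\rho^\beta$. In case (b), let
$\mu(\rho)=(1+\rho/\rho_1)^\beta$, where $\rho_1$ is any number so large that
$|v|\le\kappa m/2$ wherever $m\ge\rho_1$. Define
$$
E(s)=\sup_{\rho\ge\rho_0+|s|}\frac{\|\chi_\rho v(s)\|_{L^2}}{\rho\,\mu(\rho)} .
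$$
Since $v$ has logarithmic growth, $E$ and $\sup_y|v|/m$ are finite and
continuous in time. The bounds
\begin{equation}\label{boot}
|v|\le\kappa m,\qquad E\le\kappa\rho_0^{1/2}
\end{equation}
hold at $t_*$ with $\kappa/2$ in place of $\kappa$. We assume~\eqref{boot} on
an interval $[t_*,s_*]$ and improve it by the same factor. By continuity,
\eqref{boot} then holds on $[t_*,0]$.

\smallskip
{\it Step 1: Energy.} Let $\rho=\rho'+|s|$ with $\rho'\ge\rho_0$, and let
$\mu=\mu(\rho)$. We have
$\|v\|_{L^2(D_{2^j\rho})}\le2^{j(1+\beta)}\rho\mu E$ and
$\mu E\le C\kappa\rho$, and $|v|\le C\kappa\rho$ on $D_{4\rho}$.
So~\eqref{press} with $S=v\otimes v+v\otimes W+W\otimes v$ gives
$$
\|p-\bar p\|_{L^2(D_{2\rho})}\le C(\kappa\rho+\|W\|)\rho\mu E .
$$
Multiply~\eqref{eqW} by $\chi_\rho^2v$ and integrate by parts. For
$Y=(\rho\mu)^{-2}\|\chi_\rho v\|_{L^2}^2$, we obtain
$$
Y'+2aY\le C\big(\kappa+\rho_0^{-1}+\|W\|_{C^1}\big)E^2
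+CE\,(\rho\mu)^{-1}\|g\|_{L^2(D_{2\rho})} .
$$
In both cases, the integral of $(\rho\mu)^{-1}\|g\|_{L^2(D_{2\rho})}$ over a
unit time interval is at most $CN$, and $Y(t_*)\le CN^2$. We integrate in
time and take the supremum over $\rho'$ and $s$. Then $\bar E=\sup E$
satisfies
$$
\bar E^2\le CN^2+C(\kappa+\rho_0^{-1}+\varpi)\bar E^2+CN\bar E .
$$
Hence $\bar E\le CN$, which improves the second bound in~\eqref{boot}.

\smallskip
{\it Step 2: Vorticity.} Let $\mathcal P=\p_s+(v+W)\cdot\nabla+L$. Then
$\mathcal P\omega=\curl g-v\cdot\nabla\curl W$. By~\eqref{boot}, we have
$\mathcal P\theta\ge(a/2-\|W\|)\theta$ for $\theta=m^\beta$ and $\theta=m$.
The integral of $\sup_y|\curl g|/m^\beta$ over a unit time interval is at
most $CN$, and $|v\cdot\nabla\curl W|\le C\kappa\|W\|_{C^2}m$. We compare
$\pm\omega$ with $y_1(s)m^\beta+y_2(s)m$, where $y_1$ and $y_2$ solve the
corresponding linear differential equations. This gives
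$$
|\omega|\le C(Nm^\beta+\varpi\kappa m).
$$

{\it Step 3: Velocity.} For any $r>0$, the div-curl system gives
$$
|v(y)|\le Cr\|\omega\|_{L^\infty(D_r(y))}+Cr^{-1}\|v\|_{L^2(D_r(y))} .
$$
Take $r=C_2N\mu(m)/\kappa$, which is at most $m$ if $C_1$ is large. By Step~1,
the second term is at most $\kappa m/4$ for a large $C_2$. In case (a) we have
$\varpi=0$, and in case (b) we may assume that $m\le\rho_1$, so that
$\mu(m)\le2$. Hence the first term is at most
$C\kappa^{-1}N^2m^{2\beta}+CN\varpi m$. Since $m\ge C_1N^3$ and
$N\varpi\le c$, this is at most $\kappa m/4$. The first bound in~\eqref{boot}
is improved.

Thus $|v|+|\omega|\le Cm$ and $E\le CN$ on $[t_*,0]$. The last assertion of
the proposition follows by letting $\rho_1\to\infty$.\qed

\subsection{Proof of Proposition~\ref{P:wp}}

{\it Existence.} Normalise the stream functions of $u_0$ and $\eta$ to vanish
at $x=0$, and multiply them by $\chi_n$. We get compactly supported data that
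satisfy the same bounds, up to a constant factor. For the corresponding
solution $u^n$, Proposition~\ref{P:ap}(a) applies at any point $w$ with
$N=C\lambda(w)^\gamma$. So $|u^n|\le C\lambda^{3\gamma}$. Consequently, for
large $K=K(A,\gamma)$, the function $\theta=\log^{1/2}(K^2+|y|^2+(t-s)^2)$
satisfies $(\p_s+u^n\cdot\nabla+L)\theta\ge a\theta/2$. The maximum principle
gives $|\curl u^n|\le C\lambda^{1/2}$. We pass to the limit by compactness and
interior regularity.

\smallskip
{\it Uniqueness.} Let $u$ and $u'$ be two solutions as in the statement, both
$O(\log^{\gamma'}|x|)$, and let $z=u-u'$. Let $\rho\ge3$ and $|y|\le3\rho$.
The Calder\'on--Zygmund estimate on the disc of radius $\log^{\gamma'}\!\rho$
centred at $y$ gives, for $2<\mathsf p<\infty$,
$$
\|\nabla u\|_{L^{\mathsf p}(D_1(y))}\le C(\log\rho)^{1/2+2\gamma'/\mathsf p}.
$$
We apply the H\"older, Gagliardo--Nirenberg, and Young inequalities on unit
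discs, which raises this bound to the power $\mathsf p/(\mathsf p-1)$. For
large $\mathsf p$, we obtain
$$
\int|\nabla u|\,|\chi_\rho z|^2\dd x\le\nu\|\nabla(\chi_\rho z)\|_{L^2}^2
+C(\log\rho)^{3/4}\|\chi_\rho z\|_{L^2}^2 .
$$
Put $Y_\rho=\rho^{-2}\|\chi_\rho z\|_{L^2}^2$. Suppose that
$Y_\rho\le C\rho^{-j}$ on $[0,t]$ for all $\rho\ge3$ and some $j\ge-1/2$; this
is true for $j=-1/2$. The local energy identity for $z$ and~\eqref{press}
with $S=u\otimes z+z\otimes u'$ give
$$
Y_\rho'\le C(\log\rho)^{3/4}Y_\rho+C\rho^{-j-1}\log^{\gamma'}\!\rho,\qquad
Y_\rho(0)=0 .
$$
So $Y_\rho\le C'\rho^{-j-1/2}$. After finitely many iterations, we find that
$\|\chi_\rho z\|_{L^2}\to0$ as $\rho\to\infty$. Hence $z=0$.\qed

\subsection{Proof of Lemma~\ref{L:fast}}

For divergence-free $u$ and $v$, we have
$$
\nabla\p_i\p_j\Gamma*(u_iv_j)=\nabla(\chi\Gamma)*(\p_ju_i\,\p_iv_j)
+\nabla\p_i\p_j((1-\chi)\Gamma)*(u_iv_j).
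$$
The first operator gains one derivative in H\"older spaces, and the second
has an integrable kernel. So the norm $\|\cdot\|_m$ of this pressure term is
at most $C\|u\|_m\|v\|_m$. Let $z$ solve
$$
\p_tz+\varsigma\,(Lz+B(z))=\LL_{V(t)}z,\qquad\varsigma\in\{0,1\}.
$$
The H\"older estimates for transport-diffusion equations, which are uniform
in the viscosity (see Chapters~3 and~7 in~\cite{BCD}), give
\begin{equation}\label{hol}
\|z(t)\|_m\le C\|z(0)\|_m+C\int_0^t\big(\|V\|_{m+1}
+\varsigma\|z\|_m\big)\|z\|_m\dd s .
\end{equation}
For $\varsigma=0$ and $V=\pm W$, the equation is a bounded perturbation of a
transport equation, and~\eqref{hol} gives~(a). For $\varsigma=1$ and $V=0$,
data of size $O(K)$ keep this size for a time of order $1/K$, which
gives~(c).

In (b), the field $z=u-\alpha W$ solves the above equation with
$\varsigma=1$ and $V=\alpha W$. Since $\int\alpha=1$, estimate~\eqref{hol}
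bounds $\|z\|_{m+2}$ on $[0,\tau]$ for small $\tau$. With
$\gamma(t)=\int_0^t\alpha$, we have
$$
\p_t\big(e^{-\gamma\LL_W}z\big)=-e^{-\gamma\LL_W}(Lz+B(z)),
$$
and the right-hand side is bounded in the norm $\|\cdot\|_m$. Integrating
over $[0,\tau]$ proves~(b).\qed

\end{document}
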